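\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{subsection}

\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BF}{\mathbb F}
\newcommand{\BG}{\mathbb G}\newcommand{\BP}{\mathbb P}\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CO}{\mathcal O}\newcommand{\CalD}{\mathcal D}\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}\newcommand{\CL}{\mathcal L}\newcommand{\CP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}\newcommand{\ol}{\overline}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Sha}{Sha}
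\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spin}{Spin}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\codim}{codim}\DeclareMathOperator{\Nm}{N}

\begin{document}

\title{Selmer groups of quartic and sextic twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the mean size of the Selmer group of an endomorphism of degree $5$ of the elliptic curves $y^2=x^3+dx$ over $\BQ(i)$, and of an endomorphism of degree $7$ of the curves $y^2=x^3+d$ over $\BQ(\sqrt{-3})$. In both cases it equals $2$, as the random matrix model predicts. Consequently at least $3/4$ of the curves of the first family, and at least $5/6$ of the second, have rank zero, have a nonzero central $L$-value, and satisfy the full conjecture of Birch and Swinnerton-Dyer. The proof identifies Selmer elements with orbits of $\Sp(4)$ and $\Sp(6)$ on a cone of pure spinors. We count these orbits by means of a weight inequality which controls the cusp, and a geometric sieve for spinor varieties.
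\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Selmer groups}
Let $E$ be an elliptic curve over a number field $K$, and let $\pi$ be a nonzero endomorphism of $E$. For a place $w$ of $K$ let $\CL_w\subset H^1(K_w,E[\pi])$ be the image of $E(K_w)/\pi E(K_w)$ under the Kummer map. The Selmer group $\Sel_\pi(E)$ consists of the classes in $H^1(K,E[\pi])$ which lie in $\CL_w$ for every $w$. It is finite, and there is an exact sequence
\begin{equation}\label{descent}
0\to E(K)/\pi E(K)\to\Sel_\pi(E)\to\Sha(E)[\pi]\to0 .
\end{equation}

One would like to know the mean size of this group when $E$ moves in a family. Here is the basic example. Let $\pi$ be a prime number $\ell$, and let $E$ run over all elliptic curves over $\BQ$, ordered by height. Poonen and Rains~\cite{pr} predict the mean value $\ell+1$, and Bhargava and Shankar have proved this for $\ell=2,3,5$, see~\cite{bs2,bs3,bs5}. Each of their proofs starts from a linear representation whose orbits parametrize Selmer elements. No such representation is known for $\ell\geq7$.

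\subsection{Two families with complex multiplication}\label{families}
Throughout the paper $q$ is $5$ or $7$, and $n=q-1$. We set
\[
\begin{array}{llll}
K=\BQ(i), & E_d\colon y^2=x^3+dx, & \pi=2\pm i & \text{if } q=5;\\[2pt]
K=\BQ(\sqrt{-3}), & E_d\colon y^2=x^3+d, & \pi=2\pm\sqrt{-3} & \text{if } q=7 .
\end{array}
\]
The ring of integers $\CO=\BZ[\mu_n]$ of $K$ acts on $E_d$, and $\pi$ is an endomorphism of degree $q$. Let $\CalD$ be the set of nonzero $d\in\CO$ not divisible by the $n$-th power of a prime. It maps bijectively to $K^\times/K^{\times n}$. So the curves $E_d$, $d\in\CalD$, are all the elliptic curves over $K$ with $j=1728$, resp.\ $j=0$, each listed once. We order them by the norm $\Nm d$.

The Weil pairing makes $E_d[\pi]$ dual to $E_d[\ol\pi]$ rather than to itself. Hence the counterpart of the model of~\cite{pr} for $\Sel_\pi(E_d)$ is the kernel of a large random square matrix over $\BF_q$, subject to no symmetry. The mean size of such a kernel tends to $2$. One also expects that $E_d(K)$ is finite and $L(E_d/K,1)\neq0$ for almost all $d$.

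\subsection{Descent at $2$ and $3$}
The earlier work on curves with $j=0$ or $1728$ concerns the primes $2$ and $3$. For $j=0$, Bhargava, Elkies and Shnidman~\cite{bes} used binary cubic forms to compute the mean size of the $3$-isogeny Selmer groups over $\BQ$. Their method was extended to number fields in~\cite{bkls,sw}. In particular, the work of Shnidman and Weiss~\cite{sw} gives the mean value $2$ for the endomorphism $\sqrt{-3}$, and hence rank zero for at least half of our second family. Ruth~\cite{ruth} and Alp\"oge, Bhargava and Shnidman~\cite{abs} treated $2$-Selmer groups over $\BQ$ by counting orbits on an invariant quadric. For $j=1728$, the $2$-isogeny Selmer groups over $\BQ$ were studied by Kane and Thorne~\cite{kt}. By analytic methods, Castillo, de Faveri and Dunn~\cite{cfd} obtained rank zero over $\BQ(i)$ for a positive proportion of the squarefree quartic twists.

The method of Smith~\cite{smith} describes $\ell$-primary Selmer groups under twists of degree $\ell$. It does not apply to our $\pi$, since $q$ is prime to the degree $n$ of the twists.

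\subsection{The main result}
For a prime $p$ of $\CO$ put $\CalD_p=\{d\in K_p:0\leq\ord_pd<n\}$. By a {\em congruence family} we mean a subset of $\CalD$ defined by finitely many conditions $d\in\CF_p$, where $\CF_p\subset\CalD_p$ is nonempty, compact and open. Such a family has positive density in $\CO$. The set $\CalD$ itself is an example.

\begin{thm}\label{main}
For every congruence family $\CF$ we have
\[
\lim_{B\to\infty}\ \frac{\sum_{d\in\CF,\ \Nm d\leq B}\#\Sel_\pi(E_d)}{\#\{d\in\CF:\Nm d\leq B\}}=2 .
\]
\end{thm}

As far as we know, a finite mean value has not been obtained before for Selmer groups of isogenies of degree $7$ in a family of elliptic curves over a number field. Together with theorems of Rubin and of Burungale and Flach, Theorem~\ref{main} yields the following.

\begin{cor}\label{ranks}
Let $d$ run over a congruence family, or over the squarefree elements of $\CO$.

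{\rm(a)} The set of $d$ such that $E_d(K)$ is finite, $L(E_d/K,1)\neq0$, and the full Birch and Swinnerton-Dyer conjecture holds for $E_d/K$ has lower density at least $3/4$ if $q=5$, and at least $5/6$ if $q=7$.

{\rm(b)} The upper limit of the mean $\BZ$-rank of $E_d(K)$ is at most $1/2$ if $q=5$, and at most $1/3$ if $q=7$.
\end{cor}

We compute only the first moment, so the expected proportion $1$ in~(a) is not reached. We also say nothing about the thin subfamily $d\in\BZ$.

\subsection{Idea of the proof}
The group $H=\Sp(n)$ has an orthogonal representation $V$ of dimension $2q$. A family $X$ of maximal isotropic subspaces of $V$ has the same dimension as $H$. In fact $H$ has an open orbit in $X$, with stabilizer $\BZ/q\rtimes\BZ/2n$. These two actions occur in Rizzoli's study of generic stabilizers~\cite{riz}; we prove what we need about them in~\S\ref{stab}.

The cone $C$ of pure spinors over $X$ carries an invariant $\Delta$ of degree $2n$. We show that the $H(K)$-orbits with $\Delta=d$ correspond to the elements of $H^1(K,E_d[\pi])$. Then we follow the general plan of~\cite{bs2}, with $C$ in the place of a vector space. Three things have to be supplied.

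1) We need the asymptotic number of rational points in a dilated region of $C$. Since $C$ is homogeneous under $\Spin(V)$, this follows from mixing, as in~\cite{em}; cf.\ also~\cite{fmt}.

2) We have to show that the nonzero classes do not accumulate in the cusp of $H(K)\backslash H(\BA)$. We count the points of each Schubert cell separately, and compare the weights of a cocharacter on $\operatorname{Lie}H$ and on a tangent space of $X$. The inequality we use is of the kind introduced by Belkale and Kumar~\cite{bk}, and its equality case corresponds to the critical exponents of Sakellaridis~\cite{sak}. The main point is that, apart from finitely many curves, equality occurs only for the zero class.

3) We have to impose conditions at all primes. As in the work of H\`{\^o}, L\^e H\`ung and Ng\^o~\cite{hln} over function fields, we count only the points which are regular modulo every large prime. This replaces a squarefree sieve by a sieve in codimension two. Such a sieve is due to Ekedahl~\cite{ek} for affine space, and to Browning and Heath-Brown~\cite{bhb} for quadrics. We prove it for spinor varieties in Appendix~\ref{app}.

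\section{Setup and notation}

\subsection{Generalities}
The ring $\CO$ is principal and $\CO^\times=\mu_n$. The letter $p$ always denotes a prime of $\CO$, and $\BA=\BC\times\BA_f$ is the ring of adeles of $K$. A real number $t>0$ is viewed as an idele with trivial finite part. For a group $G$ over $K$ we write $[G]=G(K)\backslash G(\BA)$. All adelic measures are Tamagawa measures. We use that $[G]$ has volume $1$ for the split groups $\SL$, $\Sp$, $\Spin$ and for vector groups~\cite{weil}. The action of $\CO$ on $E_d$ is normalized to be tautological on the Lie algebra.

\subsection{Pure spinors}\label{spinors}
Let $r\geq3$, and let $V=K^r\oplus(K^r)^*$ with its hyperbolic quadratic form. The Clifford algebra of $V$ acts on $S=\Lambda^\bullet K^r=S^+\oplus S^-$. The standard bases define lattices $V_\CO$, $S^\pm_\CO$ and Hermitian norms $|\cdot|$ on the complexifications. We put $G=\Spin(V)$ and $\fg=\operatorname{Lie}G=\Lambda^2V$.

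A nonzero $v\in S^\pm$ is {\em pure} if its annihilator $L_v\subset V$ has dimension $r$. Let $C\subset S^+\smallsetminus\{0\}$ be the variety of pure spinors, and let $X=C/\BG_m$. We recall some standard facts, see e.g.~\cite{chev}. They hold for $S^-$ as well.

The map $v\mapsto L_v$ identifies $X$ with one of the two families of maximal isotropic subspaces. The tangent space of $X$ at $L$ is the quotient $\Lambda^2(V/L)$ of $\fg$. The Picard group of $X$ is generated by $\CO_X(1)$, the Pl\"ucker bundle is $\CO_X(2)$, and the canonical bundle is $\CO_X(2-2r)$. In particular, if $g\in G$ multiplies $v$ by a scalar $\chi$, then $\chi^2=\det(g|L_v)$. The ring $\ol K[C]$ is factorial and its units are constant.

The group $G$ acts transitively on $C$. The stabilizer of a highest weight vector $s$ is $Q=\SL(r)\ltimes U$, where $U$ is a vector group. So $C$ has a $G$-invariant volume form $\omega_C$, which is homogeneous of degree $2r-2$. It defines a Tamagawa measure on $C(\BA)$, with no convergence factors. Finally, $C$ is smooth over $\CO$, and $C(\CO)$ is the set of primitive pure spinors in $S^+_\CO$.

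For $v\in C(\BA)$ put $\|v\|=|v_\infty|\prod_p|v_p|_p^{1/2}$, where $|\cdot|_p$ is the maximum of the normalized absolute values of the coordinates. By the product formula this defines a height $\|x\|$ on $X(K)$. If $g$ stays in a compact subset of $G(\BA)$, then $\|gv\|\asymp\|v\|$.

\subsection{Rational points of the cone}
Let $Z\subset C$ be a closed $\BG_m$-stable subvariety of codimension at least $2$, possibly empty. A {\em test function} (relative to $Z$) is a product $\Phi=\prod_w\Phi_w$ of nonnegative compactly supported functions on the spaces $C(K_w)$, such that $\Phi_\infty$ is continuous, each $\Phi_p$ is locally constant, and for almost all $p$ the function $\Phi_p$ is the indicator of the set of $v\in C(\CO_p)$ whose reduction does not lie in $Z$.

\begin{prop}\label{equi}
Let $\Phi$ be a test function relative to $Z=\emptyset$. Then
\begin{equation}\label{limit}
\lim_{t\to\infty}t^{-4(r-1)}\sum_{v\in C(K)}\Phi(t^{-1}v)=\int_{C(\BA)}\Phi .
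\end{equation}
\end{prop}

\begin{proof}
Put $\Theta_t(g)=t^{-4(r-1)}\sum_{v}\Phi(t^{-1}g^{-1}v)$, a function on $[G]$. Let $z_t\in G(\BC)$ be the one-parameter subgroup which centralizes $\SL(r)$ and satisfies $z_t^{-1}s=ts$. The groups $G(K)$ and $G(\BA)$ are transitive on $C(K)$ and $C(\BA)$. Hence for a smooth compactly supported function $\varphi$ on $[G]$ unfolding gives
\[
\int_{[G]}\Theta_t\,\varphi=\int_{Q(\BA)\backslash G(\BA)}\Phi(g^{-1}s)\int_{[Q]}\varphi(yz_tg)\,dy\,dg .
\]
By strong approximation, $\varphi(\,\cdot\,g)$ is a function on $\Lambda\backslash G(\BC)$ for some lattice $\Lambda$. The group $U(\BC)$ is the horospherical subgroup expanded by right translation by $z_t$. By the equidistribution of expanding horospheres~\cite[Proposition 2.2.1]{km}, the right translates by $z_t$ of any $U(\BC)$-invariant probability measure on $\Lambda\backslash G(\BC)$ converge to the Haar measure. So the inner integral tends to $\int\varphi$, and $\Theta_t$ converges weakly to the constant $\int\Phi$.

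Now choose test functions $\Phi^\pm$ with $\int(\Phi^+-\Phi^-)$ small, such that $\Phi^-(g^{-1}v)\leq\Phi(v)\leq\Phi^+(g^{-1}v)$ for all $v$ and all $g$ in a neighbourhood of $1$. Apply the weak convergence to $\Phi^\pm$ and to a function $\varphi\geq0$ of integral $1$ supported in the image of this neighbourhood. We get $\Theta_t(1)\to\int\Phi$.
\end{proof}

Every point of $X(K)$ is represented by a primitive spinor. Summing over dyadic shells, we obtain
\begin{equation}\label{height}
\#\{x\in X(K):\|x\|\leq t\}\ll t^{4(r-1)}\qquad\text{for all }t>0 .
\end{equation}
The proposition also shows that only $o(t^{4(r-1)})$ of these points lie on a given proper closed subvariety, since the complex points of its cone form a null set.

\begin{prop}\label{sieve}
If $r\geq4$, then~\eqref{limit} holds for test functions relative to any $Z$.
\end{prop}

The proof is given in Appendix~\ref{app}.

\subsection{The symplectic group}
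Let $W$ be a symplectic space of dimension $n$ over $K$. Let $H=\Sp(W)$, $\fh=\operatorname{Lie}H=\Sym^2W$, and let $T\subset H$ be a split maximal torus. We put $V=\Sym^2W$ if $q=5$, and let $V$ be the primitive part of $\Lambda^2W$ if $q=7$. This is an orthogonal representation of dimension $2q$.

The nonzero weights of $V$ have multiplicity one. The zero weight space $V_0$ is a plane, on which a Coxeter element acts as a rotation of order $4$, resp.\ $3$. The eigenlines of this rotation are isotropic and defined over $K$. So $V$ has a hyperbolic basis of weight vectors, and from now on we use~\S\ref{spinors} with this basis and with $r=q$. The action of $H$ lifts to a homomorphism $H\to G$, which sends $T$ to the diagonal torus. Note that
\[
\dim X=q(q-1)/2=\dim H,\qquad 2r-2=2n .
\]

\section{The open orbit}

\subsection{The stabilizer}\label{stab}
In this subsection we work over $\ol K$. For $v\in C$ let $A_v\subset H$ be its stabilizer, and let $\Gamma_v\subset H$ be the stabilizer of the line through $v$. The group $\Gamma_v$ acts on this line by a character $\chi$ with kernel $A_v$.

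\begin{prop}\label{open}
The group $H$ has an open orbit $X^\circ\subset X$. For $v$ over $X^\circ$ the group $A_v$ has order $q$, and $\chi(\Gamma_v)=\mu_{2n}$. There is an isomorphism $\iota\colon\mu_n\to\BF_q^\times$ such that $\gamma\in\Gamma_v$ acts on $A_v$ by conjugation as the $\iota(\chi(\gamma)^2)$-th power.
\end{prop}

\begin{proof}
Denote the weights of $W$ by $\eps_k$, $k\in\BF_q^\times$, in such a way that $\eps_{-k}=-\eps_k$. Fix a primitive $q$-th root of unity $\zeta$. Let $a\in T$ be given by $\eps_k(a)=\zeta^k$, and let $A=\langle a\rangle$. The centralizer of $A$ in $H$ is $T$, and $N_H(A)/T=\BF_q^\times$. We will use twice the following remark.

\smallskip
$(*)$ {\em A diagonalizable subgroup of $H$ normalized by $A$ lies in $T$.} Indeed, $A$ permutes its weights on $W$. There are fewer than $q$ of them, so $A$ fixes each one, and therefore centralizes the subgroup.
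\smallskip

Let $V_k$ be the $\zeta^k$-eigenspace of $a$ in $V$. For $k=0$ this is the zero weight space. For $k\neq0$ it is the plane with weights
\begin{equation}\label{weights}
\eps_{2k}-\eps_k\quad\text{and}\quad\eps_{3k}-\eps_{2k}.
\end{equation}
Consider the maximal isotropic subspaces $L=\bigoplus_{k\in\BF_q}L_k$, where each $L_k\subset V_k$ is a line. The line $L_0$ is isotropic, and the family of $L$ is determined by the choice of $L_0$, the two choices giving different families. For $k\neq0$ the line $L_k$ is arbitrary and determines $L_{-k}$. So those $L$ which lie in $X$ form a variety $(\BP^1)^{n/2}$, stable under $N_H(A)$.

The torus $T$ acts on the factors through the differences $\eps_k-2\eps_{2k}+\eps_{3k}$ of the weights~\eqref{weights}. In the basis $\eps_1,\ldots,\eps_{n/2}$ these characters, for $k=1,\ldots,n/2$, are the rows of
\[
\begin{pmatrix}1&-3\\3&1\end{pmatrix}\quad(q=5),\qquad
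\begin{pmatrix}1&-2&1\\-1&1&2\\2&1&1\end{pmatrix}\quad(q=7).
\]
The determinant is $\pm2q$. Hence $T$ has an open orbit in $(\BP^1)^{n/2}$, with stabilizer $\pm A$. We fix $L$ in this orbit; thus no $L_k$ with $k\neq0$ is a weight line. Let $\Gamma$ be the stabilizer of $L$ in $H$, and let $\Gamma_0=\Gamma\cap N_H(A)$. The open orbit is preserved by $N_H(A)$, so $\Gamma_0/\pm A=\BF_q^\times$. In particular $\Gamma_0$ has order $2qn$ and acts irreducibly on $W$.

We claim that $\Gamma$ is finite. The automorphism $a$ of $\operatorname{Lie}\Gamma$ has prime order, and it has no nonzero fixed vector because $\Gamma\cap T$ is finite. A Lie algebra with such an automorphism is nilpotent~\cite{jac}. So the identity component of $\Gamma$ is solvable. The vectors in $W$ fixed by its unipotent radical form a nonzero $\Gamma_0$-stable subspace, so this radical is trivial. Thus the identity component is a torus, and it is trivial by $(*)$. As $\dim H=\dim X$, the orbit of $L$ is open.

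Let $b\in\Gamma_0$ map to a generator of $\BF_q^\times$; it represents a Coxeter element. The element $b^n\in\pm A$ commutes with $b$, so $b^n=\pm1$, and $b^n$ is trivial on $V$. Since $b$ permutes the $n$ lines $L_k$, $k\neq0$, cyclically, its determinant on their sum is $-1$. On $L_0$ it acts by a root of unity of order $4$, resp.\ $3$. Therefore $\chi(b)^2=\det(b|L)$ has order $n$, and $\chi(b)$ has order $2n$. The group $A$ consists of commutators, so $\chi$ induces an isomorphism $\Gamma_0/A\simeq\mu_{2n}$.

It remains to prove that $\Gamma=\Gamma_0$. Let $A'$ be the kernel of $\chi$ on $\Gamma$. The normalizer of $A$ in $A'$ is $A'\cap\Gamma_0=A$. So $A$ is a Sylow subgroup of $A'$, and by Burnside's transfer theorem it has a normal complement $R$. For a prime number $\ell$, the number of Sylow $\ell$-subgroups of $R$ is prime to $q$, so one of them is normalized by $A$. By $(*)$ its centre lies in $T\cap R\subset A\cap R=1$. Hence $R=1$. Thus $A=A'$ is normal in $\Gamma$, as required.
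\end{proof}

By a {\em complement} in $\Gamma_v$ we mean a subgroup of order $2n$. The quotient $\Gamma_v/\pm1$ is the group of affine transformations of $\BF_q$. Hence $A_v$ permutes the complements simply transitively, two distinct complements meet in $\{\pm1\}$, and every subgroup of $\Gamma_v$ not containing $A_v$ lies in a complement.

\subsection{The invariant}\label{invariant}
Fix a basis of $\fh$ over $K$. Contracting $\omega_C$ with the corresponding $\dim C-1$ vector fields, we get an $H$-invariant $1$-form $\eta$ on $C$, homogeneous of degree $2n$. Let $2n\Delta$ be its value on the Euler vector field. Then $\Delta\in K[C]$ is an invariant of degree $2n$, and $C^\circ=\{\Delta\neq0\}$ is the preimage of $X^\circ$. We write $C_d=\Delta^{-1}(d)$. By Proposition~\ref{open}, $C_d$ is a single geometric $H$-orbit for $d\neq0$.

On $C^\circ$ both $\eta$ and $d\Delta$ vanish along the $H$-orbits, and they agree on the Euler field. Hence
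\begin{equation}\label{jacobian}
\eta=d\Delta .
\end{equation}
Let $C^\reg\supset C^\circ$ be the open set where this form does not vanish, and let $Z=C\smallsetminus C^\reg$.

\begin{lem}\label{prime}
The function $\Delta$ is a prime element of $\ol K[C]$. In particular, $Z$ has codimension at least $2$.
\end{lem}

\begin{proof}
The prime factors of $\Delta$ are homogeneous. They are invariant, since $H$ is connected and has no characters. An invariant of degree $e$ which does not vanish on $C^\circ$ forces $\chi^e=1$, that is, $2n\mid e$. So $\Delta$ is prime. Therefore $C_0$ is integral, and $d\Delta\neq0$ at its generic point.
\end{proof}

\subsection{Rational orbits}
Let $F$ be a field containing $K$. For $d\in F^\times$ let $\kappa_d(\sigma)=\sigma(d^{1/n})/d^{1/n}\in\mu_n$ be the Kummer character. For $v\in C^\circ(F)$ the Galois group acts on $A_v$ by a character $\psi_v$ with values in $\BF_q^\times$.

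Let $v,v'\in C^\circ(F)$. Write $v'=uhv$ with $h\in H(\ol F)$ and $u^{2n}=\Delta(v')/\Delta(v)$. Then $h^{-1}\sigma(h)\in\Gamma_v$, and $\chi$ takes the value $u/\sigma(u)$ on this element. Since $A_{v'}=hA_vh^{-1}$, we get
\begin{equation}\label{twist}
\psi_{v'}=\psi_v\cdot\iota\bigl(\kappa_{\Delta(v')/\Delta(v)}\bigr)^{-1}.
\end{equation}
On the other hand, for $u^n=d$ the map $(x,y)\mapsto(u^2x,u^3y)$ is an isomorphism $E_1\to E_d$. It shows that the character of $E_d[\pi]$ is that of $E_1[\pi]$ multiplied by $(\kappa_d\bmod\pi)^{-1}$.

There are just two isomorphisms $\mu_n\to\BF_q^\times$, namely the reductions modulo $\pi$ and modulo $\ol\pi$. Theorem~\ref{main} for $\pi$ is equivalent to the theorem for $\ol\pi$, by complex conjugation. So we may assume that $\iota$ is the reduction modulo $\pi$. By Kummer theory, every Galois character of $K$ with values in $\BF_q^\times$ has the form $\iota(\kappa_c)$. Hence after multiplying $\omega_C$, and with it $\Delta$, by an element of $K^\times$, we have
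\begin{equation}\label{torsion}
A_v\simeq E_{\Delta(v)}[\pi]\qquad\text{for all }F\supset K\text{ and }v\in C^\circ(F).
\end{equation}
We keep this normalization. The isomorphism~\eqref{torsion} is unique up to $\BF_q^\times$. This ambiguity is harmless, since all our conditions on cohomology classes are given by subgroups.

For $v\in C^\circ(F)$ the complements in $\Gamma_v$ form an $A_v$-torsor over $F$. Let $\xi(v)$ be its class. We call $v$ {\em split} if $\xi(v)=0$, i.e.\ if some complement is Galois stable. Since $A_v$ is abelian, conjugation identifies the groups $A_v$, $v\in C_d(F)$, canonically with each other. So we may view $\xi$ as a map from $C_d(F)$ to $H^1(F,E_d[\pi])$. It commutes with field extensions, and the torsor attached to $v$ depends only on the line through $v$.

\begin{prop}\label{param}
For every $d\in F^\times$ the map $\xi$ induces a bijection
\[
H(F)\backslash C_d(F)\xrightarrow{\ \sim\ }H^1(F,E_d[\pi]).
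\]
\end{prop}

\begin{proof}
Suppose first that $C_d(F)$ contains a point $v$. Since $H^1(F,H)$ is trivial, the map which sends $hv$ to the cocycle $h^{-1}\sigma(h)$ is a bijection from $H(F)\backslash C_d(F)$ to $H^1(F,A_v)$. The torsor of complements of $hv$ is the twist of that of $v$ by this cocycle. So $\xi$ differs from this bijection by a translation.

It remains to find a point. The set $C^\circ(F)$ is nonempty, as $C$ is rational. By the previous paragraph it contains a split point $v_0$. We identify a Galois stable complement in $\Gamma_{v_0}$ with $\mu_{2n}$ by means of $\chi$. Let $u^{2n}=d/\Delta(v_0)$. The cocycle $u/\sigma(u)$ with values in $\mu_{2n}\subset H$ has the form $h^{-1}\sigma(h)$. Then $uhv_0$ is Galois invariant and lies in $C_d$.
\end{proof}

\subsection{Integral orbits}\label{integral}

\begin{lem}\label{zero}
The variety $C_0\cap C^\reg$ is an $H$-torsor.
\end{lem}

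\begin{proof}
By~\eqref{jacobian} the vector fields from $\fh$ are independent at each point of $C^\reg$. So the action map $H\times C^\reg\to C^\reg\times_{\Delta}C^\reg$ is \'etale. In particular all orbits in $C_0\cap C^\reg$ are open, and by Lemma~\ref{prime} there is only one of them. Moreover, the group scheme of stabilizers is \'etale over $C^\reg$.

Extend a point of $C_0\cap C^\reg$ to an arc $v\in C^\reg(\ol K[[z]])$ with $\Delta(v)=z$. A nontrivial element of the stabilizer of $v(0)$ would lift to a nontrivial element of $A_v$ defined over $\ol K((z))$. But by~\eqref{torsion} the Galois group of $\ol K((z))$ acts on $A_v$ by a nontrivial character.
\end{proof}

We now fix a finite set $\Sigma_0$ of primes, containing the divisors of $6q$, outside of which the above picture spreads out. Thus for $p\notin\Sigma_0$ the action of $H$ and the function $\Delta$ are defined over $\CO_p$; the closure of $Z$ is the locus where $\Delta$ is not smooth; the action map in the proof of Lemma~\ref{zero} is \'etale, and it is finite and surjective over $C^\circ$; the scheme of complements is finite \'etale over $C^\circ$; and $C_0\cap C^\reg$ is an $H$-torsor.

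We give $H(\CO_p)$ and $\CO_p$ volume $1$, and choose the measures on $H(\BC)$ and $\BC$ so that the products are the Tamagawa measures. For a function $\Phi_w$ on $C(K_w)$ and $v\in C^\circ(K_w)$ we put
\[
O_w(v)=\int_{H(K_w)}\Phi_w(h^{-1}v)\,dh .
\]
By~\eqref{jacobian}, the Tamagawa measure on $C(\BA)$ is the product of the local measures given by
\begin{equation}\label{fubini}
\int_{C(K_w)}\Phi_w=\int_{K_w}\Bigl(\,\sum_{v\in H(K_w)\backslash C_y(K_w)}\frac{O_w(v)}{\#E_y[\pi](K_w)}\Bigr)dy .
\end{equation}

\begin{lem}\label{good}
Let $p\notin\Sigma_0$, let $\Phi_p$ be the indicator of $C^\reg(\CO_p)$, and let $v\in C_d(K_p)$, $d\neq0$.

{\rm(a)} If $d\in\CalD_p$, then $O_p(v)=1$ when $\xi(v)\in\CL_p$, and $O_p(v)=0$ otherwise.

{\rm(b)} We always have $O_p(v)\leq q$, and $O_p(v)=0$ for $d\notin\CO_p$.

{\rm(c)} We have $\int\Phi_p=1$.
\end{lem}

\begin{proof}
Let $d$ be a unit. Then $E_d$ has good reduction, and $\CL_p$ is the group of unramified classes. By the theorem of Lang and Hensel's lemma, $C_d(\CO_p)$ is nonempty, and its $H(\CO_p)$-orbits are classified by $H^1(\CO_p,E_d[\pi])$. The class $\xi$ of an integral point is unramified. So $\xi$ maps these orbits bijectively onto $\CL_p$. For an integral point $v$ we get $O_p(v)=\vol\bigl(A_v(K_p)H(\CO_p)\bigr)=1$, because $A_v$ is finite over $\CO_p$.

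Let $p\mid d$. The special fibre of $C_d\cap C^\reg$ is an $H$-torsor. So by Lang and Hensel, $H(\CO_p)$ acts simply transitively on $(C_d\cap C^\reg)(\CO_p)$.Hence $O_p$ equals $\#E_d[\pi](K_p)$ on one $H(K_p)$-orbit and vanishes on the others. If moreover $\ord_pd<n$, then inertia acts nontrivially on $E_d[\pi]$ and on its Cartier dual. In this case $E_d[\pi](K_p)=0$, and $H^1(K_p,E_d[\pi])=0$ by the local Euler characteristic formula.

This proves (a) and (b). In both cases the inner sum in~\eqref{fubini} equals $1$, whence (c).
\end{proof}

\section{The cusp}

\subsection{An inequality for weights}
Let $\lambda$ be a nontrivial cocharacter of $H$ over $K$. Let $\fh^{\geq j}$ and $\fg^{\geq j}$ be the sums of the $\lambda$-weight spaces of weight at least $j$. Let $P\subset H$ and $\widetilde P\subset G$ be the parabolic subgroups with Lie algebras $\fh^{\geq0}$ and $\fg^{\geq0}$. For $x\in X$ let $F^j_x\subset T_xX$ be the image of $\fg^{\geq j}$. We put
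\[
\nu(x,\lambda)=\sum_{j\leq0}\codim F_x^j,\qquad\delta(\lambda)=\sum_{j\leq0}\codim\fh^{\geq j}.
\]
The number $\nu(x,\lambda)$ depends only on the $\widetilde P$-orbit of $x$. If $\lambda$ fixes $x$, then $-\nu(x,\lambda)$ is the sum of the negative weights on $T_xX$. The number $\delta(\lambda)$ is the sum of the positive weights on $\fh$.

\begin{prop}\label{ineq}
Let $Y\subset X$ be a $\widetilde P$-orbit. There is a class $e\in K^\times/K^{\times n}$ with the following property. If $v\in C^\circ(K)$ lies over a point $x\in Y$, is not split, and $\Delta(v)\notin e$, then $\nu(x,\lambda)<\delta(\lambda)$.
\end{prop}

\begin{proof}
For $x\in X^\circ$ the action map $\fh\to T_xX$ is an isomorphism, and it sends $\fh^{\geq j}$ into $F^j_x$. So $\nu(x,\lambda)\leq\delta(\lambda)$. We may assume that $Y$ meets $X^\circ$ and that equality holds on $Y$, since otherwise there is nothing to prove. Then
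\begin{equation}\label{equality}
\fh^{\geq j}\xrightarrow{\ \sim\ }F^j_x\qquad\text{for all }j\leq0\text{ and }x\in Y\cap X^\circ .
\end{equation}
Since $F^0_x=T_xY$, every $P$-orbit in $Y\cap X^\circ$ is open. As $Y$ is irreducible, there is a single orbit. The stabilizer $P_x=P\cap\Gamma_v$ contains $\pm1$, and we distinguish three cases.

(i) Suppose that $P_x\supset A_v$. We work over $\ol K$. After a conjugation, $x$ is the subspace $L$ from the proof of Proposition~\ref{open}, and $A_v=A$. A maximal torus of $P$ containing $A$ must be $T$. Replacing $\lambda$ by a $P$-conjugate, which does not change the filtrations, we may assume that $\lambda$ takes values in $T$.

Put $\lambda_k=\langle\eps_k,\lambda\rangle$ and $b=\max_k\lambda_k>0$. Let $m_k$ be the largest weight of $\lambda$ on $V_k$; in particular $m_0=0$. For $k\neq0$ we have by~\eqref{weights}
\[
m_k\geq\tfrac12(\lambda_{3k}-\lambda_k)\geq-b ,
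\]
and $m_k=-b$ only if $(\lambda_k,\lambda_{2k},\lambda_{3k})=(b,0,-b)$. For $q=5$ this is impossible, since $\lambda_{3k}=-\lambda_{2k}$. For $q=7$ it happens for at most one $k$: the indices $\pm2k$ are then the only ones where $\lambda$ vanishes, and the sign of $k$ is fixed by $\lambda_k=b$. Hence $m_k+m_l>-2b$ for all $k\neq l$.

Since $L_k$ is not a weight line for $k\neq0$, each $V_k/L_k$ is spanned by the image of a vector of weight $m_k$. So $T_xX=\Lambda^2(V/L)$ equals $F_x^{1-2b}$. But $\fh=\Sym^2W$ has the weight $-2b$. This contradicts~\eqref{equality}, and the first case does not occur.

(ii) Suppose that $P_x\not\supset A_v$ and $P_x\neq\{\pm1\}$. Then $P_x$ lies in a unique complement. If $v$ is rational, then $P_x$ is Galois stable, and so is this complement. Thus all the points of $C^\circ(K)$ over $Y$ are split.

(iii) Suppose that $P_x=\{\pm1\}$. Let $v,v'\in C^\circ(K)$ lie over $x,x'\in Y$. The element of $P(\ol K)$ which carries $x$ to $x'$ is unique up to sign. So conjugation by it is a Galois equivariant isomorphism $A_v\simeq A_{v'}$. By~\eqref{twist}, $\Delta(v)$ and $\Delta(v')$ lie in the same class modulo $K^{\times n}$. We take this class for $e$.
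\end{proof}

\subsection{An integrable majorant}\label{majorant}
For a finite set $\CE\subset K^\times/K^{\times n}$, let $C'$ be the set of $v\in C^\circ(K)$ which are not split and for which the class of $\Delta(v)$ is not in $\CE$. It is stable under $H(K)$. For a test function $\Phi$ we consider the function
\[
\theta_t(h)=t^{-4n}\sum_{v\in C'}\Phi(t^{-1}h^{-1}v),\qquad h\in[H].
\]

\begin{prop}\label{dominated}
There is a finite set $\CE$ such that, for every test function $\Phi$, the functions $\theta_t$ with $t\geq1$ are bounded by a single integrable function on $[H]$.
\end{prop}

\begin{proof}
Let $\fa^+\subset X_*(T)\otimes\BR$ be the closed dominant chamber. On it $\delta$ is linear, being the sum of the positive roots. For $\lambda\in\fa^+$ we write $a_\lambda=\exp\lambda\in T(\BC)$. By reduction theory there is a compact set $\Omega\subset H(\BA)$ such that
\begin{equation}\label{siegel}
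\int_{[H]}f\ll\int_{\fa^+}\sup_{k\in\Omega}f(a_\lambda k)\,e^{-2\delta(\lambda)}\,d\lambda
\end{equation}
for all measurable $f\geq0$. The factor $2$ appears because the infinite place is complex.

If $k\in\Omega$ and $\Phi(t^{-1}k^{-1}a_\lambda^{-1}v)\neq0$, then $\|a_\lambda^{-1}v\|\ll t$, and the finite part of $v$ lies in a fixed compact subset of $C(\BA_f)$. Since $K^\times$ is discrete in $\BA_f^\times$, each line contains $O(1)$ such points $v$. So it is enough to count the points $x\in X(K)$ in the image of $C'$ with $\|a_\lambda^{-1}x\|\ll t$.

The Weyl chambers of the diagonal torus of $G$ cut $\fa^+$ into finitely many closed rational polyhedral cones. Fix one of them, $\fc$, and a Borel subgroup of $G$ containing the diagonal torus for which $\fc$ is dominant. Let $X_\mu$ be a Schubert cell for this Borel subgroup. It contains the line through a basis vector $s_\mu\in S^+$ of weight $\mu$. Let $R=R^+\sqcup R^-$ be the set of weights of the tangent space of $X$ at this point, divided into positive and negative roots. From the formula for the canonical bundle we have
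\begin{equation}\label{canonical}
\sum_{\alpha\in R}\alpha=-2n\mu .
\end{equation}
The root subgroups for $R^+$ generate a vector group $N$, which acts simply transitively on $X_\mu$.

Fix a relatively compact fundamental domain for $N(K)$ in $N(\BA)$. Its conjugates by $a_\lambda^{-1}$, $\lambda\in\fc$, stay in a compact set. So translation of $u\in N(\BA)$ by an element of this domain changes $\|a_\lambda^{-1}us_\mu\|$ by a bounded factor. Writing $\beta=\sum_{\alpha\in R^+}\alpha$, we obtain for suitable constants $c,c'$
\begin{align*}
\#\{x\in X_\mu(K):\|a_\lambda^{-1}x\|\leq t\}
&\leq\vol\{u\in N(\BA):\|a_\lambda^{-1}us_\mu\|\leq ct\}\\
&=e^{2\beta(\lambda)}\vol\{u\in N(\BA):\|us_\mu\|\leq cte^{\mu(\lambda)}\}\\
&\leq e^{2\beta(\lambda)}\,\#\{x\in X_\mu(K):\|x\|\leq c'te^{\mu(\lambda)}\}\\
&\ll t^{4n}e^{2\beta(\lambda)+4n\mu(\lambda)} .
\end{align*}
In the last step we used~\eqref{height}. By~\eqref{canonical} the result is $t^{4n}e^{2\nu_\mu(\lambda)}$, where $\nu_\mu=-\sum_{\alpha\in R^-}\alpha$.

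Choose finitely many nontrivial cocharacters $\lambda_i$ which generate $\fc$. The cell $X_\mu$ lies in one orbit of the parabolic subgroup of $G$ attached to $\lambda_i$, and $\nu(x,\lambda_i)=\nu_\mu(\lambda_i)$ for $x\in X_\mu$. Let $\CE$ contain the classes provided by Proposition~\ref{ineq} for all $\fc$, $\lambda_i$ and $\mu$. If $X_\mu$ meets the image of $C'$, then the linear form $\nu_\mu-\delta$ is negative on every $\lambda_i$. So $e^{2\nu_\mu-2\delta}$ is integrable over $\fc$. By~\eqref{siegel}, $\sup_{t\geq1}\theta_t$ is integrable.
\end{proof}

We fix such a set $\CE$, and add to it the class of those $d$ for which $E_d[\pi](K)\neq0$.

\begin{cor}\label{average}
For every test function $\Phi$ relative to $Z=C\smallsetminus C^\reg$ we have
\[
\lim_{t\to\infty}\int_{[H]}\theta_t=\int_{C(\BA)}\Phi .
\]
\end{cor}

\begin{proof}
Since $[H]$ has volume $1$, by dominated convergence it suffices to show that $\theta_t(h)\to\int\Phi$ for each $h$. The function $\Phi(h^{-1}\,\cdot\,)$ is again a test function, with the same integral. In view of Proposition~\ref{sieve} we only have to check that the points outside $C'$ contribute $o(t^{4n})$ to the sum in~\eqref{limit}. For the points with $\Delta=0$ this was noted after~\eqref{height}.

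Let $p$ be a large prime. The module $E_d[\pi]$ is trivial over $K_p$ for a proportion $1/n$ of the units $d$. By~\eqref{fubini}, the points of $C^\circ(\CO_p)$ which are not split over $K_p$ form a compact open set of volume
\[
\frac1n\cdot\frac{q-1}q\cdot\Bigl(1-\frac1{\Nm p}\Bigr),
\]
while $\vol C(\CO_p)$ tends to $1$. A split rational point avoids all these sets. Applying Proposition~\ref{equi} with this condition imposed at more and more primes, we see that the split points contribute $o(t^{4n})$. The same argument applies to the points with $\Delta(v)$ in a given class modulo $K^{\times n}$: they avoid the set where $\Delta$ is a unit outside of that class modulo $K_p^{\times n}$, and the volume of this set tends to $1-1/n$.
\end{proof}

\section{The mean value}

\subsection{Choice of the test function}\label{choice}
Let $\Sigma\supset\Sigma_0$ be a finite set of primes. For $p\in\Sigma$ let $\phi_p$ be the indicator of a compact open subset of $\CalD_p$. Let $\phi_\infty\geq0$ be a continuous compactly supported function on $\BC^\times$.

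\begin{lem}\label{bad}
For $w\in\Sigma\cup\{\infty\}$ there is a nonnegative continuous compactly supported function $\Phi_w$ on $C^\circ(K_w)$, locally constant if $w$ is finite, such that
\begin{equation}\label{orbital}
O_w(v)=\begin{cases}\phi_w(\Delta(v))&\text{if }\xi(v)\in\CL_w,\\0&\text{otherwise.}\end{cases}
\end{equation}
Moreover, $\prod_w\int\Phi_w=\prod_w\int\phi_w$, the products being taken over $\Sigma\cup\{\infty\}$.
\end{lem}

\begin{proof}
The group $K_w^\times\times H(K_w)$ has finitely many orbits on $C^\circ(K_w)$, all of them open. The condition $\xi(v)\in\CL_w$ depends only on the orbit. So the right hand side of~\eqref{orbital} is a continuous $H(K_w)$-invariant function $f$, with compact support modulo $H(K_w)$. The action of $H(K_w)$ on $C^\circ(K_w)$ is proper. Take a compactly supported $\Psi\geq0$, continuous or locally constant, whose orbital integral $O^\Psi$ is positive on the support of $f$. Then $\Phi_w=f\Psi/O^\Psi$ has the required property.

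By~\eqref{fubini} and Proposition~\ref{param}, $\int\Phi_w$ is the integral of $\phi_w(d)$ multiplied by
\[
\frac{\#\bigl(E_d(K_w)/\pi E_d(K_w)\bigr)}{\#E_d[\pi](K_w)} .
\]
For $w=\infty$ this ratio is $1/q$. For $w=p$ the $\CO$-module $E_d(K_p)$ has a submodule of finite index isomorphic to $\CO_p$. So the ratio is $q$ for $p=\pi$, and $1$ for the other primes. The product of the ratios is $1$.
\end{proof}

For $p\notin\Sigma$ we take the function $\Phi_p$ of Lemma~\ref{good}. Then $\Phi=\prod_w\Phi_w$ is a test function relative to $Z$.

\subsection{Unfolding}
Put $\phi^t(d)=\phi_\infty(t^{-2n}d)\prod_{p\in\Sigma}\phi_p(d)$. For nonzero $d\in\CO$ whose class is not in $\CE$ we set
\[
s(d)=\sum_v\ \prod_{p\notin\Sigma}O_p(v),
\]
where $v$ runs over the nonsplit $H(K)$-orbits in $C_d(K)$ such that $\xi(v)\in\CL_p$ for all $p\in\Sigma$. For the remaining $d$ we set $s(d)=0$.

The stabilizer in $H(K)$ of a point of $C'$ is trivial. Hence
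\[
t^{4n}\int_{[H]}\theta_t=\sum_{v\in H(K)\backslash C'}\int_{H(\BA)}\Phi(t^{-1}h^{-1}v)\,dh=\sum_{d\in\CO}\phi^t(d)s(d).
\]
By Corollary~\ref{average} and Lemmas~\ref{good}(c) and~\ref{bad}, this is $t^{4n}\prod_w\int\phi_w+o(t^{4n})$. The sum $\sum_{d\in\CO}\phi^t(d)$ has the same asymptotics, since $\CO$ has covolume $1$ in $\BC$. We conclude that
\begin{equation}\label{mean}
\sum_{d\in\CO}\phi^t(d)\bigl(s(d)-1\bigr)=o(t^{4n}).
\end{equation}

\begin{lem}\label{compare}
{\rm(a)} For all but finitely many $d\in\CalD$ we have $s(d)=\#\Sel_\pi(E_d)-1$.

{\rm(b)} Let $d\in\CalD$, and let $e\in\CO$ be a nonzero element with $k$ distinct prime factors. Then $s(de^n)\leq q^{3k}\,\#\Sel_\pi(E_d)$.
\end{lem}

\begin{proof}
Part (a) follows from Proposition~\ref{param} and Lemma~\ref{good}(a); the exceptions are the representatives of $\CE$. In (b) we have $E_{de^n}\simeq E_d$. A class which contributes to $s(de^n)$ satisfies the Selmer conditions at all $p\nmid e$ and at all $p\in\Sigma$. For $p\notin\Sigma$ we have $\#H^1(K_p,E_d[\pi])\leq q^2$. So there are at most $q^{2k}\,\#\Sel_\pi(E_d)$ such classes. By Lemma~\ref{good}(b) each of them has weight at most $q^k$.
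\end{proof}

\subsection{Proof of Theorem~\ref{main}}
First take $\Sigma=\Sigma_0$, let each $\phi_p$ be the indicator of $\CalD_p$, and let $\phi_\infty\geq1$ on the annulus $1\leq|z|\leq2$. Since $s\geq0$, we deduce from~\eqref{mean} and Lemma~\ref{compare}(a), by summation over dyadic annuli, that
\begin{equation}\label{crude}
\sum_{d\in\CalD,\ \Nm d\leq B}\#\Sel_\pi(E_d)\ll B .
\end{equation}

Now let $\CF$ be a congruence family. Put $\CF_p=\CalD_p$ at the primes where no condition is imposed. For large $M$ let $\Sigma$ consist of all primes of norm at most $M$, let $\phi_p$ be the indicator of $\CF_p$, and let $\phi_\infty$ be arbitrary. An element of $\CO$ in the support of $\phi^t$ either lies in $\CF$, or has the form $de^n$ with $d\in\CalD$ and $\Nm e>M$. By Lemma~\ref{compare}(b) and~\eqref{crude}, the elements of the second kind contribute to~\eqref{mean} at most
\[
O\Bigl(t^{4n}\sum_{\Nm e>M}(\Nm e)^{1-n}\Bigr)=O(t^{4n}/M),
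\]
with a constant independent of $M$. We let $t\to\infty$ and then $M\to\infty$, and obtain
\[
\sum_{d\in\CF}\phi_\infty(t^{-2n}d)\bigl(\#\Sel_\pi(E_d)-2\bigr)=o(t^{4n}).
\]
Approximating from above and from below, we can replace $\phi_\infty$ by the indicator of an annulus $\epsilon\leq|z|\leq1$. By~\eqref{crude}, the disc $|z|<\epsilon$ contributes $O(\epsilon^2t^{4n})$. Since $\CF$ has positive density, the theorem follows. \qed

\section{Complements}

\subsection{Ranks and central values}
We prove Corollary~\ref{ranks}. In a congruence family the nonnegative quantity $\#\Sel_\pi(E_d)-1$ has mean value $1$. The set of squarefree $d$ is the intersection of a decreasing sequence of congruence families, whose densities converge to its own. So on this set the upper limit of the mean is at most $1$.

If $\Sel_\pi(E_d)$ has dimension $m$ over $\BF_q$, then $q^m-1\geq nm$. So in both cases the upper limit of the mean of $m$ is at most $1/n$. By~\eqref{descent}, the $\BZ$-rank of the $\CO$-module $E_d(K)$ is at most $2m$. This gives (b).

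Furthermore, $m=0$ on a set of lower density at least $1-1/n$. For these $d$ the group $E_d(K)$ is finite, and the $\pi$-primary part of $\Sha(E_d)$ is zero. We now apply two theorems about an elliptic curve $E/K$ with complex multiplication by $\CO$. According to Rubin~\cite[\S11]{rubin}, if $L(E/K,1)=0$, then either $E(K)$ is infinite, or the $p$-primary part of $\Sha(E)$ is infinite for every prime $p$ of $\CO$ not dividing $\#\CO^\times$. Hence $L(E_d/K,1)\neq0$. According to Burungale and Flach~\cite{bf}, if $L(E/K,1)\neq0$, then $\Sha(E)$ is finite and the Birch and Swinnerton-Dyer formula holds for $E/K$. This gives (a). \qed

\subsection{Other values of $q$}
The remarks of this subsection are not used in the proofs. The construction has a counterpart for $q=3$. Here $H=\SL(2)$ and $V=\Sym^4W\oplus K$. The half-spin representation is the space of binary cubic forms, every nonzero spinor is pure, and $\Delta$ is the discriminant. This is the parametrization used in~\cite{bes,bkls,sw}.

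Ellenberg, Tran and Westerland~\cite{etw} relate the enumeration of branched covers of the line to the cohomology of Nichols algebras. The affine groups of $\BF_5$ and $\BF_7$ carry finite-dimensional Nichols algebras, found by Gra\~na. By a theorem of Heckenberger, Meir and Vendramin~\cite{hmv}, these have no analogue for larger primes. For this reason we do not expect the series $q=3,5,7$ to continue.

\appendix

\section{A geometric sieve for pure spinors}\label{app}

Here we prove Proposition~\ref{sieve}. We return to the notation of~\S\ref{spinors}, with any $r\geq4$, and put $\tau=1/(2r)$. The cone $C$ is covered by linear spaces which are indexed by the pure spinors in $S^-$. We sieve in each of these spaces, and then count the incidences in two ways.

\subsection{Boxes}
By a {\em box} we mean a set $\{x\in\CO^r:|x_i|\leq R_i\}$ with $t^\tau\ll R_i\ll t$. A disc of radius $R$ contains $O(R^2/\Nm p+1)$ elements of a residue class modulo $p$. By induction on the number of variables, a polynomial of bounded degree which is nonzero modulo $p$ vanishes modulo $p$ on a proportion
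\begin{equation}\label{zippel}
O(1/\Nm p+t^{-\tau})
\end{equation}
of a box. Similarly, a nonzero polynomial over $K$ of bounded degree vanishes on a proportion $O(t^{-\tau})$.

The next lemma is a uniform version of Ekedahl's argument~\cite{ek}. We say that $x$ is a {\em simple zero of $(f,g)$ modulo $p$} if $f$ and $g$ vanish at $x$ modulo $p$, and their differentials there are independent modulo $p$.

\begin{lem}\label{box}
Let $f,g\in\CO[x_1,\ldots,x_r]$ be nonzero and coprime over $K$, of bounded degree, with coefficients of size $t^{O(1)}$. The points of a box which are simple zeros of $(f,g)$ modulo some $p$ with $\Nm p>M$ make up a proportion $O(1/M+t^{-\tau})$.
\end{lem}

\begin{proof}
The simple zeros lie on a variety of codimension $2$ and bounded degree over $\CO/p$. So they fill $O((\Nm p)^{r-2})$ residue classes. For $\Nm p\leq t^\tau$ each class occupies a proportion $O((\Nm p)^{-r})$ of the box. These primes contribute $O(1/M)$.

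Let $\Nm p>t^\tau$. At a simple zero some derivative $\partial f/\partial x_j$ is nonzero modulo $p$, and we treat each $j$ separately. Taking a resultant, we find in the ideal $(f,g)$ a nonzero polynomial $h$ which does not involve $x_j$, has bounded degree, and has coefficients of size $t^{O(1)}$. We discard the points with $h=0$, and fix all the coordinates except $x_j$. Then $p$ divides a nonzero element of size $t^{O(1)}$, which leaves $O(1)$ choices for $p$. For each of them, $x_j$ is a simple root modulo $p$ of a polynomial of bounded degree. So it lies in $O(1)$ residue classes. These primes contribute $O(t^{-\tau})$.
\end{proof}

\subsection{Neighbours}
For a pure spinor $v\in S^\pm$ let $\Pi_v=Vv\subset S^\mp$. Clifford multiplication identifies $\Pi_v$ with $V/L_v$. Every nonzero class in $V/L_v$ is represented by an anisotropic vector $y$, and $y^2$ is then a nonzero scalar. It follows that every nonzero $v'\in\Pi_v$ is pure, and that $v\in\Pi_{v'}$. If $v'=yv$, then the tangent space of $\BP(\Pi_{v'})$ at the line through $v$ is
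\begin{equation}\label{tangent}
y\wedge(V/L_v)\subset\Lambda^2(V/L_v).
\end{equation}

Let $\CP^\pm$ be the set of primitive pure spinors $v\in S^\pm_\CO$ with $t\leq|v|\leq2t$. By~\eqref{height} it has $O(t^{4(r-1)})$ elements. For $v\in\CP^\pm$ the map $y\mapsto yv$ has rank $r$ modulo every prime. So it identifies the lattice $\Lambda_v=V_\CO/(L_v\cap V_\CO)$ with $\Pi_v\cap S^\mp_\CO$. For the quotient norm on $\Lambda_v$ we have $|yv|=|y|\,|v|$. Indeed, this is clear for $v=s$, and a maximal compact subgroup of $G(\BC)$ preserves the norms and is transitive on $X(\BC)$.

The lattice $\Lambda_v$ is dual to $L_v\cap V_\CO$. Since the Pl\"ucker bundle is $\CO_X(2)$, the primitive Pl\"ucker vector of $L_v$ has length $\asymp t^2$. Hence $\Lambda_v$ has real covolume $\asymp t^{-4}$. It is generated by vectors of length at most $1$. Therefore a ball of bounded radius contains $O(t^4)$ of its points.

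We call $v$ {\em round} if every nonzero vector of $L_v\cap V_\CO$ is longer than $t^\tau$. By transference, all successive minima of $\Lambda_v$ are then $O(t^{-\tau})$. In the coordinates given by a reduced $\CO$-basis, the ball of radius $2$ in $\Lambda_v$ is contained in a box with $O(t^4)$ points.

\begin{lem}\label{round}
All but $O(t^{4r-6})$ elements of $\CP^\pm$ are round.
\end{lem}

\begin{proof}
There are $O(t^2)$ nonzero vectors $y\in V_\CO$ with $|y|\leq t^\tau$. Fix one, and choose a standard basis vector $e$ with $\langle y,e\rangle\neq0$. If $yv=0$, then $y(ev)=\langle y,e\rangle v$, so $v$ is determined by $ev$. Now $ev$ is an integral pure spinor of length at most $2t$ which is annihilated by $e$. Such spinors are pure spinors for $r-1$ in place of $r$. By~\eqref{height}, summed over their contents, there are $O(t^{4(r-2)})$ of them.
\end{proof}

By an {\em edge} we mean a pair $(v,v')\in\CP^+\times\CP^-$ with $v'\in\Pi_v$. Every spinor lies on $O(t^4)$ edges. A round spinor $v$ lies on $\gg t^4$ edges when $t$ is large. Indeed, its edges correspond to the primitive $y\in\Lambda_v$ in the shell $t/|v|\leq|y|\leq2t/|v|$. This shell contains $\asymp t^4$ lattice points, and they are equidistributed modulo any fixed ideal. By Lemma~\ref{box}, applied to two coordinate functions, the multiples of large primes are negligible. So a positive proportion of these points are primitive.

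\subsection{Counting edges}

\begin{prop}\label{tail}
Let $Z\subset C$ be closed, $\BG_m$-stable and of codimension at least $2$. For large $M$, the number of $v\in\CP^+$ whose reduction lies in $Z$ modulo some $p$ with $\Nm p>M$ is $O(t^{4(r-1)}/M)+o(t^{4(r-1)})$.
\end{prop}

\begin{proof}
At the generic point of a component of $Z/\BG_m\subset X$, choose two members of a regular system of parameters. Clear their denominators and remove their common factor. We get coprime homogeneous $f,g\in K[C]$ which have a simple zero at each point of a dense open subset of this component. By Noetherian induction $Z$ is covered by the sets of simple zeros of finitely many such pairs. The same is then true modulo all large primes. So we fix one pair $(f,g)$, given by polynomials with coefficients in $\CO$. We have to count the $v\in\CP^+$ which are simple zeros of $(f,g)$ on $C$ modulo some $p$ with $\Nm p>M$. Call them {\em bad}.

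We call an edge $(v,v')$ {\em marked} if, for some $p$ with $\Nm p>M$, the point $v$ is a simple zero modulo $p$ of the restriction of $(f,g)$ to $\Pi_{v'}\cap S^+_\CO$.

Let $v$ be bad and round, and let $p$ be a corresponding prime. Modulo $p$, the differentials of $f$ and $g$ at $v$ vanish in the radial direction. So they are independent linear forms on $\Lambda^2(V/L_v)$, that is, independent alternating forms $\alpha,\beta$ on $V/L_v$. By~\eqref{tangent}, the edge $(v,yv)$ is marked as soon as $\alpha(y,\cdot)\wedge\beta(y,\cdot)\neq0$. This quadratic expression in $y$ is not identically zero. Indeed, two linear maps whose values are everywhere dependent are either proportional or both of rank at most one, whereas a nonzero alternating form has rank at least two. By~\eqref{zippel}, all but $O\bigl((1/M+t^{-\tau})t^4\bigr)$ edges through $v$ are marked. Hence for large $M$ and $t$ every bad round $v$ lies on $\gg t^4$ marked edges.

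We now count from the other side. The variety of pairs $(v,v')$ of pure spinors with $v'\in\Pi_v$ is irreducible and smooth over $C$. So the equations $f(v)=g(v)=0$ define in it a subvariety of codimension $2$. Hence for $v'$ outside a proper closed cone, the restrictions of $f$ and $g$ to $\Pi_{v'}$ are nonzero and coprime. If such a spinor $v'$ is round, then by Lemma~\ref{box} it lies on $O\bigl((1/M+t^{-\tau})t^4\bigr)$ marked edges. By Lemma~\ref{round} and the remark after~\eqref{height}, there are only $o(t^{4(r-1)})$ other elements of $\CP^-$, and each of them lies on $O(t^4)$ edges.

Thus the number of marked edges is $t^4\bigl(O(t^{4(r-1)}/M)+o(t^{4(r-1)})\bigr)$. Comparing the two counts, and applying Lemma~\ref{round} to $\CP^+$, we obtain the proposition.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sieve}]
For large $M$, let $\Phi^M\geq\Phi$ be obtained from $\Phi$ by replacing $\Phi_p$ with the indicator of $C(\CO_p)$ for all $p$ with $\Nm p>M$. Proposition~\ref{equi} applies to $\Phi^M$, and $\int\Phi^M$ decreases to $\int\Phi$.

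A rational point $v$ with $\Phi^M(t^{-1}v)\neq0$ is the product of a primitive spinor of length $\asymp t$ and an element of a finite subset of $K^\times$, which does not depend on $M$ or $t$. If moreover $\Phi^M(t^{-1}v)\neq\Phi(t^{-1}v)$, then the reduction of this spinor lies in $Z$ modulo some $p$ with $\Nm p>M$. By Proposition~\ref{tail}, the sums in~\eqref{limit} for $\Phi^M$ and for $\Phi$ differ by $O(t^{4(r-1)}/M)+o(t^{4(r-1)})$. It remains to let $t\to\infty$ and then $M\to\infty$.
\end{proof}

\end{document}
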